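\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[margin=32mm]{geometry}

\newcommand\ten{\otimes}
\newcommand\Q{\mathbb{Q}}
\newcommand\Cx{\mathbb{C}}
\newcommand\bP{\mathbb{P}}
\newcommand\m{\mathfrak{m}}
\renewcommand\H{\mathrm{H}}
\newcommand\HH{\mathrm{HH}}
\newcommand\HC{\mathrm{HC}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Spec{\mathrm{Spec}\,}
\newcommand\Symm{\mathrm{Symm}}
\newcommand\depth{\mathrm{depth}\,}
\newcommand\gr{\mathrm{gr}}
\newcommand\cdh{\mathrm{cdh}}
\newcommand\oR{\mathbf{R}}
\newcommand\oL{\mathbf{L}}
\newcommand\DB{\underline{\Omega}}
\newcommand\sF{\mathscr{F}}
\newcommand\sG{\mathscr{G}}
\newcommand\sH{\mathscr{H}}
\newcommand\sI{\mathscr{I}}
\newcommand\sO{\mathscr{O}}
\newcommand\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
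\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{properties}[theorem]{Properties}

\begin{document}

\title{$K$-regularity and the codimension of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For excellent rings containing $\Q$, we prove that $K_{p+1}$-regularity implies regularity in codimension $2p$. Such a ring of dimension $d$ is therefore regular as soon as it is $K_n$-regular for some $n\ge d/2+1$, whereas Vorst's conjecture asks for $n=d+1$. This answers a question of Haesemeyer and Weibel. It follows from a sharp result on Du Bois complexes, previously known for local complete intersections: if these agree with the sheaves of K\"ahler forms in degrees up to $p$, then the singular locus has codimension at least $2p+1$.
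\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Pri}, Pridham computed functions on the $K$-theory presheaf of a complex scheme by dividing the presheaf into two parts. One part is insensitive to nilpotents. Goodwillie's comparison \cite{Goo} identifies the other with cyclic homology, where the problem becomes one of multilinear algebra over the ground field. Goodwillie's comparison also bears on a different question, namely how singular a ring can be if its $K$-theory presheaf is constant on affine spaces in low degrees.

A commutative ring $A$ is called $K_n$-regular if $K_n(A)\cong K_n(A[t_1,\ldots,t_m])$ for all $m$. Vorst conjectured in \cite{Vor} that a $K_{d+1}$-regular ring of dimension $d$, essentially of finite type over a field, is regular. In characteristic zero this was proved by Corti\~nas, Haesemeyer and Weibel \cite{CHW}. Kerz, Strunk and Tamme \cite{KST} extended their theorem to excellent $\Q$-algebras, and, following \cite{GH}, treated varieties over perfect fields.

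For special classes of singularities, far less than $K_{d+1}$-regularity is needed. Using the work of Musta\c{t}\u{a} and Popa \cite{MP}, Haesemeyer and Weibel \cite{HW} showed that a $K_{p+1}$-regular affine local complete intersection in characteristic zero is regular in codimension $2p$. Shen \cite{She} then showed that $K_2$-regularity already makes it regular, and the same is true of toric varieties by \cite{HHW}; quotient singularities are studied in \cite{SS}. In \cite[\S 3]{HW}, Haesemeyer and Weibel ask whether their bound holds without the complete intersection hypothesis, singling out surfaces as the first case.

We answer this question in all dimensions. Corollary \ref{maincor} says that for any excellent $\Q$-algebra $A$ and any $p\ge 1$,
\[
 A \text{ is $K_{p+1}$-regular} \quad\implies\quad A \text{ is regular in codimension } \max(2p,3).
\]
Behind it lies Theorem \ref{DBthm}, which concerns any scheme $X$ of finite type in characteristic zero for which the maps $\Omega^j_X\to\DB^j_X$ to the Du Bois complexes are quasi-isomorphisms for $j\le p$. It shows that $X$ is normal and regular in codimension $2p$, and that the sheaves $\Omega^j_X$ are reflexive for $j \le p$. This removes the complete intersection hypothesis from the codimension bound of \cite{MP}. The general bound available before was codimension $p$ \cite[\S 2]{HW}, and quadric cones show that $2p$ cannot be improved.

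The reduction from $K$-theory to differential forms is recalled in \S \ref{linsn}. The form of Goodwillie's comparison used there is older than \cite{Pri}, and comes from \cite{Cor,CHSW,CHW,CHWW}. The new arguments are in \S\S \ref{koszulsn}--\ref{regsn}. They make no use of minimal exponents or of the Hodge filtration on local cohomology, which are the tools of the complete intersection case. Instead, we compare two ways of testing a form at a closed point: its order of vanishing on the blow-up, and the multilinear functions it defines on an infinitesimal neighbourhood.

Proposition \ref{depthprop} uses this comparison to bound the depth of $\Omega^j$ from below. At an isolated singularity of dimension $d\le 2p$, the bound and local duality force $\m\Omega^j=(x_1,\ldots,x_d)\Omega^j$ for $j=\lfloor d/2\rfloor$ and general $x_i \in \m$. Proposition \ref{secantprop} shows that the secants of the tangent cone make such an equality impossible.

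We do not decide whether $K_2$-regularity implies regularity in every dimension. This and other limits of the method are discussed in \S \ref{limitsn}.

\tableofcontents

\section{From $K$-theory to differential forms}\label{linsn}

All rings are commutative, all schemes are separated, and $k$ is a field of characteristic zero. A scheme is regular in codimension $n$ if all its local rings of dimension at most $n$ are regular.

\subsection{Preliminaries on Du Bois complexes}

\subsubsection{Standard properties}

\begin{definition}
For $X$ essentially of finite type over $k$, the $j$th Du Bois complex is $\DB^j_{X/k}:=\oR a_*a^*\Omega^j_{-/k}$, where $a$ is the morphism from the $\cdh$ site of $X$ to its Zariski site. We omit $k$ when it is understood. For $X=\Spec A$, we regard this as a complex $\DB^j_A$ of $A$-modules.
\end{definition}

\begin{properties}\label{DBprops}
We will use the following facts, for which see \cite{DB}, \cite[\S 7.3]{PS} and \cite{HJ}.
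\begin{enumerate}
\item\label{hyper} For any hyperresolution $\varepsilon\co X_{\bullet}\to X$, we have $\DB^j_X\simeq\oR\varepsilon_*\Omega^j_{X_{\bullet}}$. This complex has coherent cohomology, concentrated in non-negative degrees. Its formation commutes with localisation and with extension of $k$.

\item\label{tf} The sheaf $\sH^0\DB^j_X$ has no non-zero local sections with nowhere dense support. The sheaf $\sH^0\DB^0_X$ is the structure sheaf of the seminormalisation of $X_{\mathrm{red}}$.

\item\label{blowup} If $\pi\co Y\to X$ is proper and an isomorphism away from a closed subscheme $Z$ with preimage $E$, then there is an exact triangle
\[
 \DB^j_X\to\oR\pi_*\DB^j_Y\oplus\DB^j_Z\to\oR\pi_*\DB^j_E.
\]

\item\label{top} If $X$ is a normal variety of dimension $d$, then $\DB^j_X\simeq 0$ for $j>d$, and $\DB^d_X\simeq\rho_*\omega_{\tilde{X}}$ for any resolution $\rho\co\tilde{X}\to X$. Thus $\DB^d_X$ is a subsheaf of the canonical sheaf $\omega_X$.

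\item\label{poincare} If $X$ is of finite type over $\Cx$ and $\xi\in X(\Cx)$, there is a spectral sequence whose terms $E_1^{ab}$ are the analytic stalks of $\sH^b\DB^a_X$ at $\xi$, converging to $\Cx$ in degree $0$. Its first differential is compatible with the de Rham differential on K\"ahler forms.
\end{enumerate}
\end{properties}

We follow the terminology of \cite{SVV}; the word ``strictly'' is omitted in \cite{HW}.

\begin{definition}
Say that $X$ is strictly $p$-Du Bois over $k$ if $\Omega^j_{X/k}\to\DB^j_{X/k}$ is a quasi-isomorphism for all $0\le j\le p$.
\end{definition}

\subsubsection{Changing the ground field}

The next lemma lets us treat every point as a closed point. Its first assertion also appears in \cite[\S 2]{HW}.

\begin{lemma}\label{fieldlemma}
Let $A$ be essentially of finite type and strictly $p$-Du Bois over $k$, and let $F\subset A$ be a finitely generated field extension of $k$. Then $A$ is strictly $p$-Du Bois over $F$. For $j\le p$, the module $\Omega^j_{A/k}$ is a finite iterated extension of copies of the modules $\Omega^i_{A/F}$ with $i\le j$.
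\end{lemma}
\begin{proof}
Put $W=\Omega^1_{F/k}$. On any $F$-scheme $Y$ there is a natural Koszul complex
\[
 C^j_Y=\bigl(\Symm^j_FW\ten_F\sO_Y\to\ldots\to W\ten_F\Omega^{j-1}_{Y/k}\to\Omega^j_{Y/k}\bigr)
\]
in cochain degrees $[-j,0]$, with $\sH^0C^j_Y=\Omega^j_{Y/F}$. If $Y$ is regular and essentially of finite type, then
\[
 0\to W\ten_F\sO_Y\to\Omega^1_{Y/k}\to\Omega^1_{Y/F}\to 0
\]
is an exact sequence of vector bundles, so $C^j_Y$ resolves $\Omega^j_{Y/F}$.

For a hyperresolution $X_{\bullet}$ of $\Spec A$, the hypothesis now gives
\[
 C^j_A\simeq\oR\Gamma(X_{\bullet},C^j_{X_{\bullet}})\simeq\DB^j_{A/F}.
\]
The left side has no cohomology in positive degrees and the right side has none in negative degrees. Both are therefore quasi-isomorphic to $\H^0C^j_A=\Omega^j_{A/F}$.

The same exact sequence gives a finite filtration of $\Omega^j_{X_{\bullet}/k}$ with graded pieces $\Lambda^{j-i}W\ten_F\Omega^i_{X_{\bullet}/F}$. Applying $\oR\Gamma$ gives the last statement.
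\end{proof}

\begin{definition}\label{modeldef}
Let $A$ be a local ring essentially of finite type over $k$. Lifting a transcendence basis of the residue field gives a subfield $F\subset A$ such that $A$ is the local ring of an $F$-scheme of finite type at a closed point. Descend this scheme and closed point to a finitely generated subfield $F_0\subset F$, and base change along an embedding $F_0\to\Cx$. We call the local ring $A_{\Cx}$ at a point over the given one a complex model of $A$.
\end{definition}

By faithful flatness and separability of the field extensions, $A$ and $A_{\Cx}$ have the same dimension, and one is regular or normal if and only if the other is. The same holds for regularity and normality of their punctured spectra. The modules $\Omega^j_{A/F}$ and $\Omega^j_{A_{\Cx}/\Cx}$ have the same depth. By Property \ref{DBprops}(\ref{hyper}), the cone of $\Omega^j\to\DB^j$ has cohomology in the same degrees for $A/F$ as for $A_{\Cx}/\Cx$.

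\subsection{Goodwillie's comparison and $K$-regularity}

The de Rham presheaf of \cite{Pri} makes a functor insensitive to nilpotents. For questions about singularities we also need descent for blow-ups, and $\cdh$ sheafification provides both properties.

\begin{definition}
For a presheaf $G$ of spectra on $A$-schemes of finite type, let $\Phi G(A)$ be the homotopy fibre of $G(A)\to\oR\Gamma_{\cdh}(\Spec A,G)$. Write $\HH^k$ and $\HC^k$ for the Hochschild and cyclic homology complexes over $k$.
\end{definition}

The following is due to Corti\~nas, Haesemeyer and Weibel \cite[Corollary 1.7, Lemma 2.3 and Proposition 4.8]{CHW}; see also \cite[\S 2]{HW}. We recall its derivation.

\begin{proposition}\label{CHWprop}
If $A$ is essentially of finite type over $k$ and $K_{p+1}$-regular, then $A$ is strictly $p$-Du Bois over $k$, and $\Omega^{p+1}_{A/k}\to\H^0\DB^{p+1}_{A/k}$ is surjective.
\end{proposition}
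\begin{proof}
Goodwillie's comparison for nilpotent ideals extends, by \cite{Cor,CHSW,CHW}, to an equivalence $\Phi K\simeq\Sigma\Phi\HC^{\Q}$. Evaluating it on $A[t]$ gives isomorphisms
\[
 K_{n+1}(A[t])/K_{n+1}(A)\cong\pi_n\Phi\HH^{\Q}(A)\ten_{\Q}t\Q[t]
\]
for all $n$, as in \cite{CHWW}. Since $K_n$-regularity implies $K_{n-1}$-regularity \cite{Vor}, we have $\pi_n\Phi\HH^{\Q}(A)=0$ for $n\le p$. The functor $\Phi$ commutes with homotopy colimits, so the same vanishing holds for
\[
 \Phi\HH^k(A)\simeq\Phi\HH^{\Q}(A)\ten^{\oL}_{\HH^{\Q}(k)}k.
\]
By the Hodge decomposition of Hochschild homology, the map $\H^q(\oL\Omega^j_{A/k})\to\H^q\DB^j_{A/k}$ is thus bijective for $j-q\le p$ and surjective for $j-q=p+1$. Its source is $\Omega^j_{A/k}$ for $q=0$ and vanishes for $q>0$, while its target vanishes for $q<0$.
\end{proof}

\section{Differential forms near a closed point}\label{koszulsn}

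Throughout this section, $(A,\m)$ is the local ring of a complex scheme of finite type at a closed point. We write
\[
 d=\dim A,\qquad V=\m/\m^2,\qquad e=\dim V,\qquad \Omega^j=\Omega^j_{A/\Cx},\qquad\DB^j=\DB^j_{A/\Cx},
\]
and fix generators $y=(y_1,\ldots,y_e)$ of $\m$. We denote the image of $\Omega^j$ in $\H^0\DB^j$ by $M^j$.

\subsection{Koszul cohomology and the blow-up}

\begin{definition}
Given a sequence $x=(x_1,\ldots,x_r)$ in $A$ and a complex $N$ of $A$-modules, write $\H^*(x;N)$ for the cohomology of the total Koszul cochain complex $\Lambda^{\bullet}(\Cx^r)\ten N$. The Koszul differential is multiplication by $\sum_a\epsilon_a\ten x_a$, for the standard basis $\epsilon_a$ of $\Cx^r$.
\end{definition}

The depth of a finitely generated module $N$ is the least $i$ with $\H^i(y;N)\ne 0$, by \cite[\S 1.6]{BH}.

\begin{definition}
A finite sequence $x$ in $\m$ is a reduction if $\m^{n+1}=(x)\m^n$ for some $n$, and a minimal reduction if in addition it has $d$ terms.
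\end{definition}

Thus $y$ is a reduction. The minimal reductions are the lifts of linear systems of parameters for $\gr_{\m}A$, so they exist by Noether normalisation.

The next lemma is a theorem of Brian\c{c}on--Skoda type. The exact Koszul complex in its proof is the one used for ideals in \cite{LT} and \cite[\S 9.6]{Laz}, and a derived argument of this kind is applied to Du Bois singularities in \cite{MMRS}.

\begin{lemma}\label{skodalemma}
Let $x$ be a reduction, and take $j\ge 1$ and $t\ge 0$. If $i<j+t$, then every Koszul cocycle $\phi\in\Lambda^i(\Cx^r)\ten\m^tM^j$ has zero image in $\H^i(x;\DB^j)$.
\end{lemma}
\begin{proof}
Let $Y$ be the blow-up of $\Spec A$ along $\m$, with exceptional divisor $E$ and invertible ideal $\sI=\m\sO_Y$. Let $\sF$ be the homotopy fibre of $\DB^j_Y\to\DB^j_E$. Since $j\ge 1$, the complex $\DB^j$ of the closed point vanishes, so Property \ref{DBprops}(\ref{blowup}) gives $\DB^j\simeq\oR\Gamma(Y,\sF)$. The complex $\sF$ has no cohomology in negative degrees. Setting
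\[
 \sG:=\sH^0\sF=\ker(\sH^0\DB^j_Y\to\sH^0\DB^j_E),
\]
we therefore have $M^j\subset\Gamma(Y,\sG)$, and $M^j\to\DB^j$ factors through $\oR\Gamma(Y,\sG)$. By Property \ref{DBprops}(\ref{tf}), any local generator $s$ of $\sI$ acts injectively on $\sG$.

Locally on $Y$ we may write $y_a=sz_a$, and then
\[
 dy_{a_1}\wedge\ldots\wedge dy_{a_j}=s^{j-1}(s\alpha+ds\wedge\beta)
\]
for K\"ahler forms $\alpha,\beta$ on $Y$. The form $s\alpha+ds\wedge\beta$ pulls back to zero on $E$, so defines a section of $\sG$. Hence
\[
 \m^tM^j\subset\Gamma(Y,\sI^{j+t-1}\sG)\subset\Gamma(Y,\sI^i\sG).
\]

It follows that $\phi$ is a global cocycle in the subcomplex
\[
 \sG\to\Cx^r\ten\sI\sG\to\Lambda^2(\Cx^r)\ten\sI^2\sG\to\ldots\to\Lambda^r(\Cx^r)\ten\sI^r\sG
\]
of the Koszul complex of $\sG$. Dividing by powers of $s$ identifies this subcomplex locally with the Koszul complex of $\sG$ for the sequence $(x_1/s,\ldots,x_r/s)$. That sequence generates the unit ideal because $x$ is a reduction. The subcomplex is thus exact, and has no hypercohomology. Consequently $\phi$ vanishes in $\H^i(x;\oR\Gamma(Y,\sG))$, and hence in $\H^i(x;\DB^j)$.
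\end{proof}

\begin{corollary}\label{topcor}
If $A$ is normal of positive dimension, with canonical module $\omega$, and $x$ is a minimal reduction, then the map $\Omega^d\to\omega$ sends $\m\Omega^d$ into $(x)\omega$.
\end{corollary}
\begin{proof}
By Property \ref{DBprops}(\ref{top}), $\DB^d$ is a submodule of $\omega$, so $\H^d(x;\DB^d)=\DB^d/(x)\DB^d$. All cochains of degree $d$ are cocycles, so we can apply Lemma \ref{skodalemma} with $i=j=d$ and $t=1$.
\end{proof}

\subsection{Multilinear functions and depth}

\begin{definition}\label{lambdadef}
For $\alpha\in\Omega^j$, write $\alpha(0)$ for its image in $\Omega^j/\m\Omega^j=\Lambda^jV$. Define $\lambda\co\Omega^j\to\Lambda^{j+1}V$ by $\lambda(\alpha):=(d\alpha)(0)$.
\end{definition}

For $a\in\m$ with class $\bar{a}\in V$, the Leibniz rule gives
\begin{equation}\label{leibniz}
 \lambda(a\alpha)=\bar{a}\wedge\alpha(0).
\end{equation}

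\begin{remark}
For $B=A/\m^2$ and $j\ge 1$, the map $\lambda$ identifies $\Lambda^{j+1}V$ with the top Hodge summand $\Omega^j_B/d\Omega^{j-1}_B$ of $\HC^{\Cx}_j(B)$. Goodwillie's comparison thus turns alternating forms on $V$ into functions on $K_{j+1}(B)$. These are multilinear functions on $K$-theory of the kind computed in \cite{Pri}. The same infinitesimal neighbourhood is used to detect symbols in \cite{GH,KST}.
\end{remark}

\begin{proposition}\label{depthprop}
Take $j\ge 1$, and assume that $\Omega^j\to\DB^j$ has a left inverse in the derived category of $A$. Then $\depth\Omega^j\ge j$. If moreover $2j<e$, then $\depth\Omega^j\ge j+1$.
\end{proposition}
\begin{proof}
By hypothesis $\Omega^j=M^j$, and the maps $\H^i(y;\Omega^j)\to\H^i(y;\DB^j)$ are injective. Lemma \ref{skodalemma} with $t=0$ shows that they are zero for $i<j$, which gives the first statement.

Now suppose that $2j<e$. Identify $\Cx^e$ with $V^*$ so that $\epsilon_a$ is the basis dual to $\bar{y}_a$, and take a cocycle $\phi=\sum_I\epsilon_I\ten\phi_I$ in $\Lambda^jV^*\ten\Omega^j$. Applying $\lambda$ to the cocycle equation $\sum_{a,I}(\epsilon_a\wedge\epsilon_I)\ten y_a\phi_I=0$ and using \eqref{leibniz}, we find
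\[
 \sum_{a,I}(\epsilon_a\wedge\epsilon_I)\ten(\bar{y}_a\wedge\phi_I(0))=0\quad\text{in }\Lambda^{j+1}V^*\ten\Lambda^{j+1}V.
\]
In other words, $\phi(0)\in\Lambda^{2j}(V^*\oplus V)$ is annihilated by the symplectic element $\sum_a\epsilon_a\wedge\bar{y}_a$. By the linear hard Lefschetz theorem for a symplectic space of dimension $2e$, multiplication by this element is injective in degrees less than $e$. Thus $\phi(0)=0$, so $\phi$ has coefficients in $\m\Omega^j$. Lemma \ref{skodalemma} with $t=1$ now shows that its class is zero, so $\H^j(y;\Omega^j)=0$.
\end{proof}

\subsection{Secants of the tangent cone}

The following proposition needs no hypothesis on Du Bois complexes. Intersecting two tangent spaces, as we do in its proof, is a standard device for varieties of small codimension \cite{Zak}.

\begin{proposition}\label{secantprop}
Let $A$ be a domain and $x$ a minimal reduction. If $\m\Omega^j=(x)\Omega^j$ for some $j$ with $1\le j\le d/2$, then $A$ is regular.
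\end{proposition}
\begin{proof}
Assume that $A$ is singular, so $c:=e-d$ is positive. Let $L\subset V$ be the $d$-dimensional span of the $\bar{x}_a$. Let $C=\Spec\gr_{\m}A\subset V^*$ be the tangent cone, and $Q\subset\Symm^2V$ the degree $2$ part of its ideal. If we present $\hat{A}$ as a quotient of $\Cx[\![y_1,\ldots,y_e]\!]$, then the relations have order at least $2$, and $Q$ consists of their quadratic parts. Hence
\[
 \m\Omega^j/\m^2\Omega^j=(V\ten\Lambda^jV)/(dQ\wedge\Lambda^{j-1}V).
\]
Here $dq\in V\ten V$ is the polar bilinear form of $q$, and the wedge product is taken in its second factor. The hypothesis therefore gives
\begin{equation}\label{span}
 V\ten\Lambda^jV=L\ten\Lambda^jV+dQ\wedge\Lambda^{j-1}V.
\end{equation}

The multiplication map $V\ten\Lambda^jV\to\Lambda^{j+1}(V/L)$ is surjective. It kills the right side of \eqref{span}, since the forms $dq$ are symmetric. Thus $c\le j$, and so
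\[
 d-c\ge d-j\ge j.
\]

For $u\in V^*$, put
\[
 T_u:=\{w\in V^*\,:\,dq(u,w)=0\text{ for all }q\in Q\}.
\]
Suppose that $u$ is a non-zero element of the annihilator $L^{\perp}\subset V^*$, and that $T_u$ contains independent vectors $w_1,\ldots,w_j$. Then $u\ten(w_1\wedge\ldots\wedge w_j)$ is a non-zero functional on $V\ten\Lambda^jV$ killing the right side of \eqref{span}. To reach a contradiction, it thus suffices to find $0\ne u\in L^{\perp}$ with $\dim T_u\ge d-c$.

Since $A$ is a domain essentially of finite type over $\Cx$, the cone $C$ has pure dimension $d$. For $\xi\in C(\Cx)$, the space $T_{\xi}$ contains the Zariski tangent space of $C$ at $\xi$, so $\dim T_{\xi}\ge d$. The linear projection $C\to L^*$ is finite and surjective, and its generic degree is the multiplicity of $A$. An unmixed local ring of multiplicity one is regular \cite[Theorem 40.6]{Nag}, so every fibre of the projection has length at least $2$.

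If some fibre contains distinct points $\xi,\xi'$, take $u=\xi-\xi'\in L^{\perp}$. Then $T_u$ contains $T_{\xi}\cap T_{\xi'}$, which has dimension at least $2d-e=d-c$.

Otherwise every fibre is a single non-reduced point. For each $\xi\in C(\Cx)$, a non-zero tangent vector to the fibre then gives $0\ne u\in L^{\perp}\cap T_{\xi}$, and by symmetry $\xi\in T_u$. The closed subset
\[
 \{(\xi,[u])\in C\times\bP(L^{\perp})\,:\,\xi\in T_u\}
\]
therefore surjects onto $C$, and has dimension at least $d$. As $\bP(L^{\perp})$ has dimension $c-1$, one of the fibres over it has dimension at least $d-c+1$. The corresponding space $T_u$ contains that fibre, so has the dimension required.
\end{proof}

\section{Regularity in low codimension}\label{regsn}

\subsection{Isolated singularities}

We keep the notation of \S \ref{koszulsn}. In this subsection we also assume that $A$ is normal, that $d\ge 2$, and that the punctured spectrum $U$ is regular. Then $\omega=\Gamma(U,\Omega^d_U)$, and by Property \ref{DBprops}(\ref{tf}), $M^j$ is the image of $\Omega^j$ in $\Gamma(U,\Omega^j_U)$.

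\begin{lemma}\label{MCMlemma}
Let $j,l\ge 1$ with $j+l=d$. If $\depth\Omega^j\ge j+1$ and $\depth\Omega^l\ge l+1$, then $\depth\Omega^l=d$.
\end{lemma}
\begin{proof}
Let $\omega^{\bullet}$ be the dualising complex of $A$, shifted so that its lowest cohomology is $\omega$ in degree $0$. Put $D=\oR\Hom_A(\Omega^l,\omega^{\bullet})$. By local duality, $\H^{d-i}_{\m}(\Omega^l)$ is the Matlis dual of $\H^iD$, and $\oR\Gamma_{\m}D$ is concentrated in degree $d$. The wedge product gives $D|_U\simeq\Omega^j_U$. For $1\le i\le d-2$, we thus have
\[
 \H^iD\cong\H^i(U,\Omega^j_U)\cong\H^{i+1}_{\m}(\Omega^j).
\]
This vanishes for $1\le i\le j-1$, so $\H^a_{\m}(\Omega^l)=0$ for $l+1\le a\le d-1$. The groups with $a\le l$ vanish by hypothesis.
\end{proof}

\begin{lemma}\label{duallemma}
Let $j,l\ge 0$ with $j+l=d$. If $\depth\Omega^j\ge 2$ and $\depth M^l=d$, then $\m\Omega^j=(x)\Omega^j$ for every minimal reduction $x$.
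\end{lemma}
\begin{proof}
The first hypothesis and the wedge product give
\[
 \Omega^j=\Gamma(U,\Omega^j_U)=\Hom_U(\Omega^l_U,\Omega^d_U)=\Hom_A(M^l,\omega).
\]
Take $\alpha\in\m\Omega^j$. Every element of $M^l$ lifts to $\Omega^l$, so by Corollary \ref{topcor} the homomorphism $\alpha$ sends $M^l$ into $(x)\omega$.

The completion $\hat{A}$ is finite over $P=\Cx[\![x_1,\ldots,x_d]\!]$, with $\hat{\omega}\cong\Hom_P(\hat{A},P)$. Hence $\hat{\Omega}^j\cong\Hom_P(\hat{M}^l,P)$, and $\alpha$ corresponds to a homomorphism with values in $(x)P$. Having depth $d$, the module $\hat{M}^l$ is free over $P$. Therefore $\alpha\in(x)\hat{\Omega}^j$, and $\alpha\in(x)\Omega^j$ by faithful flatness.
\end{proof}

\begin{theorem}\label{localthm}
If $\Omega^i\to\DB^i$ has a left inverse in the derived category of $A$ for $i=\lfloor d/2\rfloor$ and for $i=\lceil d/2\rceil$, then $A$ is regular.
\end{theorem}
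\begin{proof}
Put $j=\lfloor d/2\rfloor$ and $l=\lceil d/2\rceil$. Assume that $A$ is singular, so $e\ge d+1\ge 2l$.

If $e>2l$, then Proposition \ref{depthprop} gives $\depth\Omega^j\ge j+1\ge 2$ and $\depth\Omega^l\ge l+1$. By Lemma \ref{MCMlemma}, the module $M^l=\Omega^l$ has depth $d$. Lemma \ref{duallemma} then gives $\m\Omega^j=(x)\Omega^j$, contradicting Proposition \ref{secantprop}.

Otherwise $e=d+1=2l$. Then $A=S/(f)$, where $S$ is the local ring of a smooth variety and $f$ has order at least $2$. Since $U$ is regular, the partial derivatives of $f$ generate an $\m$-primary ideal of the Cohen--Macaulay ring $A$. Their Koszul complex is thus exact in degrees less than $d$, so
\[
 0\to A\xrightarrow{df}\Omega^1_S\ten_SA\xrightarrow{df}\ldots\xrightarrow{df}\Omega^l_S\ten_SA
\]
is a minimal free resolution of $\Omega^l$. The Auslander--Buchsbaum formula gives $\depth\Omega^l=d-l=l-1$, contradicting the first statement of Proposition \ref{depthprop}.
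\end{proof}

For threefolds, we can also exploit the surjectivity in Proposition \ref{CHWprop}.

\begin{proposition}\label{threeprop}
If $d=3$, the ring $A$ is strictly $1$-Du Bois, and $\Omega^2\to\H^0\DB^2$ is surjective, then $A$ is regular.
\end{proposition}
\begin{proof}
In the spectral sequence of Property \ref{DBprops}(\ref{poincare}), we have $E_1^{1,1}=E_1^{0,2}=0$. Thus $E_2^{3,0}=E_{\infty}^{3,0}=0$, so every element of $E_1^{3,0}$ is the differential of an element of $E_1^{2,0}$. By hypothesis the latter comes from an analytic K\"ahler form. The map $\Omega^3\to\DB^3$ is therefore surjective on analytic stalks, and by faithful flatness $M^3=\DB^3$.

Lemma \ref{skodalemma} now gives $\H^i(y;M^3)=0$ for $i<3$, so $\depth M^3=3$. As $A$ is normal, Lemma \ref{duallemma} applies with $j=0$ and $l=3$. It shows that $\m$ is generated by three elements.
\end{proof}

\subsection{Higher Du Bois singularities}

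The next lemma answers a further question from \cite[\S 3]{HW}. Its proof is the analogue for forms of the argument with Dennis--Stein symbols in \cite[\S 1]{HW}.

\begin{lemma}\label{normallemma}
If $X$ is essentially of finite type and strictly $1$-Du Bois over $k$, then $X$ is normal.
\end{lemma}
\begin{proof}
By Property \ref{DBprops}(\ref{tf}), $X$ is reduced. If it is not normal, let $(A,\m)$ be a complex model of the local ring at a generic point of the non-normal locus. Then $A$ has positive dimension and its punctured spectrum is normal. By Lemma \ref{fieldlemma} it is strictly $1$-Du Bois, so it is seminormal and $\depth\Omega^1_A\ge 1$.

Let $\mathfrak{r}$ be the Jacobson radical of the normalisation $\tilde{A}$. The finite extension $A\subset\Cx+\mathfrak{r}$ is bijective on spectra and trivial on residue fields, so $\m=\mathfrak{r}$ by seminormality. Since $A\ne\tilde{A}$, the ring $\tilde{A}$ has at least two maximal ideals. After completion we thus have $\hat{\m}=\mathfrak{a}\oplus\mathfrak{b}$, for non-zero ideals with $\mathfrak{a}\mathfrak{b}=0$.

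Choose $a\in\mathfrak{a}\setminus\mathfrak{a}^2$ and $b\in\mathfrak{b}\setminus\mathfrak{b}^2$. The form $a\,db=-b\,da$ in $\hat{\Omega}^1_A$ is killed by both $\mathfrak{a}$ and $\mathfrak{b}$. It is non-zero, because $\lambda(a\,db)=\bar{a}\wedge\bar{b}\ne 0$. This contradicts $\depth\Omega^1_A\ge 1$.
\end{proof}

\begin{theorem}\label{DBthm}
Let $X$ be essentially of finite type and strictly $p$-Du Bois over a field $k$ of characteristic zero, with $p\ge 1$. Then $X$ is normal and regular in codimension $2p$, and $\Omega^j_{X/k}$ is reflexive for all $j\le p$.
\end{theorem}
\begin{proof}
Normality is Lemma \ref{normallemma}. Let $A$ be a complex model of the local ring at a generic point of the singular locus. It is normal and singular, of some dimension $d\ge 2$, and its punctured spectrum is regular. By Lemma \ref{fieldlemma} it is strictly $p$-Du Bois. Theorem \ref{localthm} therefore gives $\lceil d/2\rceil>p$, so $d>2p$.

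For reflexivity, it suffices to show that $\Omega^j_{X/k}$ has depth at least $2$ at each singular point $\xi$. Choose $F\subset\sO_{X,\xi}$ as in Definition \ref{modeldef}. By what we have just proved, a complex model of $\sO_{X,\xi}$ has embedding dimension greater than $2p$. Hence $\Omega^i_{\sO_{X,\xi}/F}$ has depth at least $2$ for $1\le i\le p$, by Proposition \ref{depthprop}. The same holds for $i=0$ by normality. The last statement of Lemma \ref{fieldlemma} completes the proof.
\end{proof}

\begin{remark}
For varieties which are not local complete intersections, the definition of $p$-Du Bois singularities in \cite{SVV} imposes regularity in codimension $2p$ and reflexivity of $\sH^0\DB^j_X$ for $j\le p$ as separate conditions. Theorem \ref{DBthm} shows that strictly $p$-Du Bois varieties satisfy both automatically.
\end{remark}

\subsection{$K$-regular rings}

\begin{corollary}\label{maincor}
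Let $A$ be an excellent Noetherian $\Q$-algebra. If $A$ is $K_{p+1}$-regular for some $p\ge 1$, then $A$ is regular in codimension $\max(2p,3)$.

In particular, if $A$ has finite dimension $d$ and is $K_n$-regular for some $n\ge d/2+1$, then $A$ is regular.
\end{corollary}
\begin{proof}
The ring $A$ is $K_2$-regular and $K_1$-regular. It is thus reduced, so has finite normalisation by excellence. By \cite[\S 1]{HW}, a $K_2$-regular Noetherian $\Q$-algebra with finite normalisation is normal.

If the conclusion fails, localise at a singular prime of least height. Localisation preserves $K_{p+1}$-regularity \cite[1.9]{Vor}. We may therefore assume that $(A,\m)$ is a singular normal local ring of dimension at most $\max(2p,3)$, with regular punctured spectrum.

By excellence, $\hat{A}$ is also normal with regular punctured spectrum. Choose a coefficient field $k$. By Artin's algebraisation theorem for isolated singularities \cite[Theorem 3.8]{Art}, we have $\hat{A}\cong\hat{B}$, for the local ring $B$ of a $k$-scheme of finite type at a closed point. By faithful flatness, $B$ is normal and singular, with regular punctured spectrum.

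For each of $R=A,\hat{A},B$, the punctured spectrum is regular, so its $K$-theory is homotopy invariant. The cofibre of $K(R)\to K(R[t_1,\ldots,t_m])$ can thus be calculated with supports over the closed point of $\Spec R$. Completion of $R$ does not change $K$-theory with these supports \cite[Theorems 2.6.3 and 7.1]{TT}. The three cofibres therefore agree, and $B$ is $K_{p+1}$-regular.

Proposition \ref{CHWprop} and Theorem \ref{DBthm} now give $\dim B>2p$. This leaves only $p=1$ and $\dim B=3$. In that case, Proposition \ref{CHWprop} shows that a complex model of $B$ satisfies the hypotheses of Proposition \ref{threeprop}, so $B$ is regular, a contradiction.

The final statement follows by taking $p=n-1$, except when $d=0$ and $n=1$. In that case $A$ is reduced and Artinian, so regular.
\end{proof}

\subsection{Sharpness and remaining questions}\label{limitsn}

\subsubsection{Quadric cones}

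A hypersurface is strictly $p$-Du Bois exactly when its minimal exponent is at least $p+1$, by \cite{MOPW,JKSY}. The cone $z_1^2+\ldots+z_{2p+2}^2=0$ has minimal exponent $p+1$, and is singular in codimension $2p+1$. Thus Theorem \ref{DBthm} is optimal for every $p$. The resolution in the proof of Theorem \ref{localthm} shows that $\Omega^p$ has depth exactly $p+1$ at the vertex, so the second bound in Proposition \ref{depthprop} is also attained.

\subsubsection{$K_2$-regularity in higher dimensions}

We do not claim that Corollary \ref{maincor} is optimal. The results of \cite{She,HHW} leave open the possibility that every $K_2$-regular affine variety in characteristic zero is smooth. Our corollary proves this up to dimension three, and shows that the singular locus of a counterexample would have codimension at least four. The proof of Proposition \ref{CHWprop} also gives the vanishing of $\H^q\DB^j$ for all $j$ and all $q\ge\max(1,j-p-1)$. We have not used this for $j>p$.

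\subsubsection{Positive characteristic}

Besides resolution of singularities, two steps depend on characteristic zero. One is the Hodge decomposition in Proposition \ref{CHWprop}, which separates forms of different degrees. The other is the Lefschetz argument in Proposition \ref{depthprop}. We do not know whether Corollary \ref{maincor} holds in positive or mixed characteristic.

\end{document}
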